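# The sharp asymptotics of Pickands' constant for small index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Pickands' constant $\mathcal H_\alpha$, which governs the probability that a stationary Gaussian process of local index $\alpha$ exceeds a high level. The goal is to determine its behavior as $\alpha\to0$, where the existing bounds differ by a factor exponential in $1/\alpha$. We prove that

$$
\mathcal H_\alpha\sim\frac{e^{1/2-2\gamma}}{2\pi\,\mathrm{Ai}'(a_1)}\Big(\frac2\alpha\Big)^{2/3}\Big(\frac{e^3\alpha}{2}\Big)^{1/\alpha}\exp\Big\{a_1\Big(\frac2\alpha\Big)^{1/3}\Big\},
$$

where $\gamma$ is Euler's constant and $a_1=-2.338\ldots$ is the largest zero of the Airy function. The proof has three parts: (i) uniform tail bounds for the maximum of an exactly scale-invariant process, (ii) a linear equation for this tail, whose only error term is the overlap of two adjacent intervals, and (iii) a limit law for the maximum that fixes the remaining constant. We also expand the expected supremum of fractional Brownian motion as its Hurst index tends to zero.

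## I. Introduction

Suppose that a centered stationary Gaussian process, with covariance $1-|t|^\alpha+o(|t|^\alpha)$ near the origin, is monitored over an interval. Pickands [25] found the probability that it exceeds a high level, up to a constant $\mathcal H_\alpha$ that depends only on $\alpha\in(0,2]$. Constants of this kind appear in the false alarm rates of scan statistics and change detection rules [31], in Gaussian queues [8], and throughout the extreme value theory of Gaussian fields [26].

The known values are $\mathcal H_1=1$ and $\mathcal H_2=\pi^{-1/2}$, so much of the literature concerns bounds, particularly for small $\alpha$. Shao [29] showed that $\mathcal H_\alpha^{\,\alpha}/\alpha$ stays between two positive constants as $\alpha\to0$. Further lower bounds appear in [9], [16]. A folklore conjecture, discussed in [8], [11], stated that $\mathcal H_\alpha=1/\Gamma(1/\alpha)$. Harper [17] disproved it by showing that

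$$
\mathcal H_\alpha\ge (1.1527)^{1/\alpha}/\Gamma(1/\alpha)
$$

for small $\alpha$. To our knowledge this is the best earlier lower bound, and even the correct base of the exponential has remained open.

Our first contribution settles this problem. We obtain an explicit asymptotic equivalent of $\mathcal H_\alpha$, stated in Corollary IV.1. In particular, the correct base in the display above is $e^2/2=3.694\ldots$.

The problem can also be viewed through logarithmically correlated fields, which arise from fractional Brownian motion as its Hurst index vanishes [14], [23]. That convergence alone does not determine $\mathcal H_\alpha$. It describes a bounded range of scales, whereas the maximum is built from an order of $1/\alpha$ dyadic scales, across which the variance per scale decays. For branching Brownian motion, such decay produces a cube-root correction [13] whose coefficient involves the Airy zero [21]. The same mechanism operates here.

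Our second contribution concerns the maximum itself. We identify its limit law with an explicit centering. We also give the first two terms of the expected supremum of fractional Brownian motion with small Hurst index $H$, whose order $H^{-1/2}$ was found in [6].

To see where the formula comes from, split the unit interval into halves. If exceedances never occurred in both halves, scale invariance would make the tail of the maximum solve a linear equation. The relevant solution is a parabolic cylinder function, and $\mathcal H_\alpha$ is its coefficient. This function has a largest zero, while a tail probability is positive. The linear equation must therefore fail near that zero, which forces the tail to be of order one there. This determines $\mathcal H_\alpha$ up to a bounded factor. The factor is then found by matching two terms of the linear solution with the tail of the limit law. Matching of this type goes back to work on fronts with a cutoff [7] and on near-critical branching Brownian motion [5].

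Section II sets up the problem, and Section III gives bounds that are uniform in $\alpha$. Section IV derives the linear equation, the limit law and the asymptotic formula. Section V treats fractional Brownian motion, and Section VI lists some remaining questions. The longer proofs are in the appendices.

## II. Problem formulation

Let $B_\alpha$ be fractional Brownian motion with $B_\alpha(0)=0$ and $\mathrm E(B_\alpha(t)-B_\alpha(t'))^2=|t-t'|^\alpha$. Pickands' constant is

$$
\mathcal H_\alpha:=\lim_{T\to\infty}\frac1T\,\mathrm E\exp\Big\{\sup_{0\le t\le T}\big(\sqrt2B_\alpha(t)-t^\alpha\big)\Big\}.
$$

Let $X$ be a continuous centered stationary Gaussian process whose covariance is $1-|t|^\alpha+o(|t|^\alpha)$ near zero and is less than one elsewhere. Pickands' theorem [25], [26] states that, for every fixed $T>0$,

$$
\mathrm P\Big(\sup_{[0,T]}X>y\Big)\sim\frac{T\,\mathcal H_\alpha}{\sqrt{2\pi}}\;y^{2/\alpha-1}e^{-y^2/2}\qquad\text{as }y\to\infty. \tag{1}
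$$

Throughout, $\alpha$ is below a sufficiently small absolute constant, and

$$
n:=2/\alpha,\qquad \mu:=n-\tfrac12 .
$$

The number $n$ need not be an integer. The letters $c,C$ denote positive constants that do not depend on $\alpha$, and $\xi$ denotes an independent standard normal variable.

### A. The process

We use the scale decomposition of Bacry and Muzy [3]. Put $k(t):=(1-|t|)_+$. Let $\{Y_s(t):s\ge0,\ t\in\mathbb R\}$ be a continuous centered Gaussian field with

$$
\mathrm E\,Y_s(t)Y_{s'}(t')=k(t-t')+\int_0^{s\wedge s'}k\big(e^r(t-t')\big)\,dr .
$$

For each $t$, the process $Y_s(t)-Y_0(t)$ is a standard Brownian motion in $s$. The increments after time $s$ are independent of the past. They are also independent on sets at distance at least $e^{-s}$. Define

$$
X_s:=\sqrt\alpha\Big(Y_0+\sqrt{1-\alpha}\int_0^se^{-r/n}\,dY_r\Big),\qquad X:=X_\infty,\qquad R_s:=X-X_s,
$$

taking continuous versions. Direct integration gives $\mathrm E\,X(0)X(t)=(1-|t|^\alpha)_+$, so (1) applies to $X$. It also gives

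$$
\mathrm E\,R_s(0)R_s(t)=(1-\alpha)e^{-\alpha s}-|t|^\alpha+\alpha e^{(1-\alpha)s}|t|,\qquad |t|\le e^{-s}. \tag{2}
$$

This covariance is nonnegative and vanishes for $|t|\ge e^{-s}$. The process $R_s$ has the law of $e^{-s/n}R_0(e^s\,\cdot)$.

Write $M:=\sup_{[0,1]}X$. Comparing covariances shows that

$$
\big(X(e^{-s}t)\big)_{t\in[0,1]}\overset{d}{=}\big(\sqrt{1-e^{-\alpha s}}\;\xi+e^{-s/n}X(t)\big)_{t\in[0,1]}. \tag{3}
$$

### B. The normalized tail

Let $D_{n-1}$ be the parabolic cylinder function. It solves $D''=(y^2/4-\mu)D$ and satisfies $D_{n-1}(y)\sim y^{n-1}e^{-y^2/4}$ as $y\to\infty$. Let $y_0$ be its largest zero. We measure levels relative to $y_0$ by setting

$$
y(z):=y_0+\frac z{\sqrt n},\qquad b(z):=\frac{y(z)}{\sqrt n},\qquad p(z):=\mathrm P\big(M>y(z)\big).
$$

For a standard Brownian motion $W$, define a diffusion $Z$ started at $z$ by

$$
y(Z_s)=e^{s/n}\Big(y(z)-\sqrt\alpha\int_0^se^{-r/n}\,dW_r\Big). \tag{4}
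$$

Its generator is $\mathcal A:=\partial_z^2+b(z)\partial_z$. Denote its semigroup by $P_s$. By (3),

$$
P_sp(z)=\mathrm P\Big(\sup_{[0,e^{-s}]}X>y(z)\Big). \tag{5}
$$

Finally, put

$$
v(z):=\frac{\sqrt n\,D_{n-1}(y(z))}{D_{n-1}'(y_0)},\qquad g(z):=v(z)\,e^{-(y(z)^2-y_0^2)/4}.
$$

Both functions are positive on $(0,\infty)$ and vanish at zero with derivative one. The equation for $D_{n-1}$ gives $(\mathcal A+1)g=0$. More generally, on $(0,\infty)$,

$$
(\mathcal A+1)(g\varphi)=g\,\frac{(v^2\varphi')'}{v^2}. \tag{6}
$$

By (1), the limit $K_\alpha:=\lim_{z\to\infty}p(z)/g(z)$ exists, and

$$
\mathcal H_\alpha=K_\alpha\,\frac{\sqrt{2\pi n}\;e^{y_0^2/4}}{D_{n-1}'(y_0)}. \tag{7}
$$

The asymptotics of the fraction in (7) are classical and are recorded in Lemma C.1. Our task is therefore to find the limit of $K_\alpha$.

## III. Universal bounds

We first show that $y_0$ and $n^{-1/2}$ are the correct location and scale.

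**Theorem III.1.** *There are constants $c,C>0$ such that $p(z)\le Cg(z)$ for all $z\ge1$, and $p(-C)\ge c$.*

*Proof.* See Appendix A. ∎

The bounds have the following interpretation. At scale $e^{-s}$ there are about $e^s$ distinguishable locations. At each of them, $Z_s$ is the normalized gap that the finer scales must still cover. Since $e^sg(Z_s)$ is a martingale, $g$ measures the expected number of locations whose gap ever becomes small. The first bound is the resulting union bound. The second says that a gap near the zero of $g$ is covered with probability bounded away from zero.

## IV. Methodology

### A. A linear equation for the tail

Let $q(z)$ be the probability that $X$ exceeds $y(z)$ on both $[0,\frac12]$ and $[\frac12,1]$. By (5) and inclusion–exclusion,

$$
q=2P_{\log2}\,p-p .
$$

**Proposition IV.1.** *For all $z\ge1$, we have $q(z)\le Cg(z)z^{-5}$.*

*Proof.* See Appendix A. ∎

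To turn this into a differential equation, we average over one dyadic scale:

$$
\bar p:=\frac1{\log2}\int_0^{\log2}e^sP_sp\,ds .
$$

**Theorem IV.1.** *For all $z\ge1$, we have $0\le \bar p(z)/g(z)-K_\alpha\le Cz^{-3}$.*

*Proof.* Integrating $\partial_s(e^sP_sp)=(\mathcal A+1)e^sP_sp$ gives $(\mathcal A+1)\bar p=q/\log 2$ in the sense of distributions. Since $q$ is bounded, $\bar p$ has a locally absolutely continuous derivative. By (6), the ratio $\varphi:=\bar p/g$ satisfies

$$
(v^2\varphi')'=\frac{v^2q}{g\log2}.
$$

The right side is integrable on $[1,\infty)$, by Proposition IV.1 and the bound $v(z)\le z$ of Lemma C.1. Hence $v^2\varphi'$ has a limit at infinity.

By (1), (5) and dominated convergence, $\varphi(z)\to K_\alpha$ as $z\to\infty$. Since $v(z)\to0$, the limit of $v^2\varphi'$ must be zero. Therefore

$$
\varphi(z)-K_\alpha=\frac1{\log2}\int_z^\infty\!\!\int_x^\infty\frac{v(u)^2}{v(x)^2}\,\frac{q(u)}{g(u)}\,du\,dx .
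$$

Lemma C.1 gives $v(u)/v(x)\le u/x$. The double integral is thus at most $C\int_z^\infty x^{-2}\int_x^\infty u^{-3}\,du\,dx\le Cz^{-3}$. ∎

The error is uniform in $\alpha$. This allows us to recover $K_\alpha$, which is defined at infinitely high levels, from the limit of $p$ at fixed $z$.

### B. The limit law

Define

$$
U_s(t):=2(s+1)-\sqrt2\,Y_s(t),\qquad \mathcal D_s:=e^{s+1}\int_0^1U_s(t)e^{-U_s(t)}\,dt .
$$

This is the derivative martingale of critical Gaussian multiplicative chaos [12]. The moments of its limit were predicted in [15] and follow from the subcritical formula of Remy and Zhu [27].

**Proposition IV.2.** *The martingale $\mathcal D_s$ converges almost surely to a positive limit $\mathcal D$. With $G$ the Barnes function,*

$$
\mathrm E\,\mathcal D^{\theta}=\frac{G(4-2\theta)}{G(1-\theta)\,G(2-\theta)^2\,G(4-\theta)},\qquad 0<\theta<1. \tag{8}
$$

*Proof.* See Appendix A. We include the deduction because the normalization matters. ∎

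The constants $K_\alpha$ are bounded by Theorem III.1, and the functions $p$ are monotone. Every sequence $\alpha\to0$ therefore has a subsequence along which

$$
K_\alpha\to K\quad\text{and}\quad p\to w\ \text{ pointwise}. \tag{9}
$$

Put $Q_rw(z):=\mathrm E\,w(z+2r+\sqrt{2r}\,\xi)$. By Lemma C.1, $b(0)\to2$ and $g(z)\to ze^{-z}$. Thus $P_rp\to Q_rw$. Theorems III.1 and IV.1 give $w(z)\le C(1+z_+)e^{-z}$ and

$$
\bar w(z):=\frac1{\log2}\int_0^{\log2}e^rQ_rw(z)\,dr=\big(Kz+O(z^{-2})\big)e^{-z},\qquad z\ge1. \tag{10}
$$

The next theorem identifies $w$ as the tail of a randomly shifted Gumbel law, of the form found by Lalley and Sellke [19] for branching Brownian motion.

**Theorem IV.2.** *Along any sequence satisfying (9),*

$$
w(z)=1-\mathrm E\exp\{-Ke^{-z}\mathcal D\}\qquad\text{for all }z\in\mathbb R .
$$

*Proof.* See Appendix A. ∎

### C. The asymptotic formula

The parenthesis in (10) contains no constant term. Only one positive value of $K$ is compatible with this.

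**Theorem IV.3.** *As $\alpha\to0$, we have $K_\alpha\to e^{1-2\gamma}/(2\pi)$.*

*Proof.* Consider a sequence satisfying (9). Theorem III.1 shows that $w$ is not identically zero, so $K>0$ by Theorem IV.2. We compute

$$
J(\eta):=\int_{\mathbb R}e^{(1-\eta)z}\,\bar w(z)\,dz
$$

in two ways as $\eta\downarrow0$. From (10) and $0\le\bar w\le2$,

$$
J(\eta)=K\eta^{-2}+O(1). \tag{11}
$$

On the other hand, applying $e^rQ_r$ multiplies the corresponding integral of $w$ by $e^{r\eta^2}$. Theorem IV.2 therefore gives

$$
J(\eta)=\big(1+O(\eta^2)\big)\,\frac{\Gamma(\eta)}{1-\eta}\,K^{1-\eta}\,\mathrm E\,\mathcal D^{1-\eta}.
$$

We use $G(x+1)=\Gamma(x)G(x)$, $G(1)=1$ and $G'(1)=(\log2\pi-1)/2$ in (8). This yields

$$
\mathrm E\,\mathcal D^{1-\eta}=\frac{\Gamma(1+2\eta)\,G(1+2\eta)}{\eta\,\Gamma(2+\eta)\,G(1+\eta)^4}=\frac{1-(\gamma+\log2\pi)\eta+O(\eta^2)}{\eta}.
$$

Since $\Gamma(\eta)=\eta^{-1}(1-\gamma\eta+O(\eta^2))$,

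$$
J(\eta)=\frac K{\eta^2}+\frac{K\,(1-2\gamma-\log2\pi-\log K)}{\eta}+O(1).
$$

Comparison with (11) gives $\log K=1-2\gamma-\log2\pi$. All subsequential limits thus coincide. ∎

**Corollary IV.1.** *As $\alpha\to0$,*

$$
\mathcal H_\alpha\sim\frac{e^{1/2-2\gamma}}{2\pi\,\mathrm{Ai}'(a_1)}\Big(\frac2\alpha\Big)^{2/3}\Big(\frac{e^3\alpha}{2}\Big)^{1/\alpha}\exp\Big\{a_1\Big(\frac2\alpha\Big)^{1/3}\Big\}.
$$

*In particular, $\big(\mathcal H_\alpha\,\Gamma(1/\alpha)\big)^\alpha\to e^2/2$.*

*Proof.* Lemma C.1 gives $y_0^2/4=\mu+a_1\mu^{1/3}+o(1)$ and the asymptotics of $D_{n-1}'(y_0)$. Substituting in (7),

$$
\mathcal H_\alpha\sim\frac{K_\alpha\sqrt n}{\mathrm{Ai}'(a_1)}\;\mu^{-\mu/2-1/12}\,e^{3\mu/2+a_1\mu^{1/3}} .
$$

Since $\mu=n-\frac12$, we have $\mu^{-\mu/2}e^{3\mu/2}\sim e^{-1/2}n^{1/4}(e^3/n)^{n/2}$. Theorem IV.3 gives the first claim. The second follows from Stirling's formula. ∎

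## V. Extension to the supremum of fractional Brownian motion

The preceding results also describe the typical size of the maximum.

**Theorem V.1.** *(i) Let $\Lambda$ be a standard Gumbel variable independent of $\mathcal D$. As $\alpha\to0$,*

$$
\sqrt n\,M-2n-a_1n^{1/3}\ \xrightarrow{\ d\ }\ \Lambda+\log\mathcal D+\tfrac12-2\gamma-\log2\pi .
$$

*(ii) For fractional Brownian motion with Hurst index $H\to0$,*

$$
\mathrm E\sup_{0\le t\le1}B_{2H}(t)=\sqrt{\frac2H}+\frac{a_1}{\sqrt2}\,H^{1/6}+O(\sqrt H).
$$

*Proof.* See Appendix B. ∎

## VI. Conclusion and discussions

We have determined $\mathcal H_\alpha$ up to a factor $1+o(1)$ as $\alpha\to0$. The argument transfers information from very high levels to the typical level of the maximum, where an exactly solvable limit is available.

Two questions remain. The first is the rate of convergence, which our compactness argument does not provide. The formula is not a numerical approximation for moderate $\alpha$: at $\alpha=1$ it gives about $0.1$, whereas $\mathcal H_1=1$. The second is the analogous problem for isotropic fields in higher dimensions, where formula (8) would need a replacement.

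## Appendix A. Proofs in Sections III and IV

### Proof of Theorem III.1

*Upper bound.* Attach a Brownian motion $W(t)$ to each $t\in[0,1)$ as follows. If the smallest dyadic interval containing $t$ and $t'$ has length $2^{-j}$, the two motions agree until time $j\log2$ and have independent increments afterwards.

The variables $\sqrt\alpha\int_0^\infty e^{-r/n}dW_r(t)$ have variance one and covariance $1-2^{-j\alpha}\le1-|t-t'|^\alpha$. By Slepian's inequality [30], their maximum over any finite set stochastically dominates that of $X$.

Let $z>1$. If one of these variables exceeds $y(z)$, the corresponding diffusion (4) tends to $-\infty$, so it hits $1$. Let $\tau$ be the hitting time of $1$ for a single diffusion. There are $2^{j+1}$ distinct paths during $(j\log2,(j+1)\log2]$. Hence

$$
p(z)\le2\,\mathrm E_z[e^\tau;\tau<\infty]\le\frac{2g(z)}{g(1)} .
$$

The last inequality is optional stopping for the nonnegative local martingale $e^{s\wedge\tau}g(Z_{s\wedge\tau})$. The bound is trivial at $z=1$, and $g(1)\to e^{-1}$.

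*Lower bound.* Let $\tau_0$ be the hitting time of zero. We first show that

$$
\int_0^\infty e^{(1-1/n)r}\,\mathrm E_z\big[g(Z_r)^2;\,r<\tau_0\big]\,dr\le C\qquad\text{for all }z>0. \tag{12}
$$

By Lemma C.1, $z/2\le v(z)\le z$ on $[0,L]$ with $L=cn^{1/3}$, and $g\le Cf$ on $(0,\infty)$, where $f(z):=e^{-z/2}$. Put

$$
\bar f:=\frac{\int_0^Lv^2f}{\int_0^Lv^2}\le\frac Cn,\qquad \varphi(z):=n\bar f+\int_{z\wedge L}^L\frac1{v(x)^2}\int_0^xv(u)^2\big(f(u)-\bar f\big)\,du\,dx .
$$

Since $f$ decreases, the inner integral is nonnegative. It vanishes at $x=L$ and is at most $C\min(x^3,1)$. Thus $\varphi$ is $C^1$ and piecewise $C^2$, and $n\bar f\le\varphi\le C$.

The expression $(v^2\varphi')'/v^2$ equals $\bar f-f$ on $(0,L)$. It is zero on $(L,\infty)$, where $f\le\bar f$. By (6),

$$
(\mathcal A+1-1/n)(g\varphi)\le-gf\le-cg^2 .
$$

Itô's formula and the boundedness of $g\varphi$ give (12).

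Now let hats denote the objects $y_0,g,\mathcal A$ with $n$ replaced by $\hat n:=n-1$. The field $X$ is unchanged. Set

$$
y:=\sqrt{1-\alpha}\,\big(\hat y_0+3/\sqrt{\hat n}\big).
$$

Lemma C.1 gives $y=y_0+O(n^{-1/2})$. With $\sigma:=(1+1/\hat n)s$, define

$$
\hat Z_s(t):=\sqrt{\hat n}\,\Big(\frac{e^{\sigma/n}\,(y-X_\sigma(t))}{\sqrt{1-\alpha}}-\hat y_0\Big).
$$

For each $t$, this is a diffusion with generator $\hat{\mathcal A}$.

Condition on $Y_0$, within the event $\{\sup_{[0,1]}|Y_0|\le1\}$. This event has positive probability independent of $\alpha$, and on it $\hat Z_0(t)\in[1,5]$ for all $t\in[0,1]$. Consider the martingales

$$
N_s(t):=e^s\hat g(\hat Z_s(t))\,\mathbf 1\Big\{\min_{r\le s}\hat Z_r(t)>0\Big\},\qquad \bar N_s:=\int_0^1N_s(t)\,dt .
$$

We have $\bar N_0\ge c$. If $|t-t'|=e^{-(1+1/\hat n)r}$, the two driving Brownian motions are independent after time $r$. Consequently,

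$$
\mathrm E\,N_s(t)N_s(t')=\mathrm E\,N_{s\wedge r}(t)N_{s\wedge r}(t')\le\tfrac12\big(\mathrm EN_r(t)^2+\mathrm EN_r(t')^2\big).
$$

Integrating over $t,t'$ and applying (12) with $\hat n$ gives

$$
\mathrm E\bar N_s^2\le4\int_0^1\!\!\int_0^\infty e^{-(1+1/\hat n)r}\,\mathrm EN_r(t)^2\,dr\,dt\le C .
$$

Thus $\bar N_s$ converges almost surely and in $L^2$. By Cauchy–Schwarz, $\mathrm P(\bar N_\infty>0)\ge c$.

It remains to check that $\bar N_\infty=0$ on $\{M<y\}$. For fixed $\alpha$, scaling and a Gaussian union bound show that $\sup_{[0,1]}|R_\sigma|$ is of order at most $e^{-\sigma/n}\sqrt\sigma$ in probability. Hence $X_\sigma\to X$ uniformly, almost surely along a subsequence. On $\{M<y\}$, the minimum of $\hat Z_s$ then grows exponentially along this subsequence. Since $\hat g(z)\le Ce^{-z/2}$, we get $\bar N_\infty=0$. Therefore $\mathrm P(M\ge y)\ge c$, which proves the second bound. ∎

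### Proof of Proposition IV.1

Let $I_j$ be the interval of length $2^{-j}$ centered at $\frac12$, and fix an integer $J\ge1$. Suppose that $X$ exceeds $y(z)$ at points $t\le\frac12\le t'$, but nowhere in $I_J$. Let $j<J$ be the largest index with $t,t'\in I_j$.

After rescaling $I_j$ to $[0,1]$, the two points lie in $[0,\frac14]$ and $[\frac12,1]$, or in $[0,\frac12]$ and $[\frac34,1]$. In each case the two sets are at distance $\frac14$. By Lemma C.2 and (3), there is an absolute constant $\delta_0>0$ such that

$$
q\le P_{J\log2}\,p+2\sum_{j<J}P_{j\log2}\big(p^{1+\delta_0}\big). \tag{13}
$$

Put $F(z):=g(z)z^{-6}$. By (6) and the bound $2v'/v\ge-b(z)\ge-2-z/n$ of Lemma C.1,

$$
\frac{\mathcal AF}{F}\le-1+\frac{42}{z^2}+\frac{12}z+\frac6n\le0\qquad\text{for }z\ge20,\ n\ge30 .
$$

Let $\tau$ be the hitting time of $20$. For $z\ge20$, optional stopping gives

$$
\mathrm P_z(\tau<\infty)\le CF(z),\qquad \mathrm E_z[F(Z_s);s<\tau]\le F(z),\qquad \mathrm E_z[g(Z_s);s<\tau]\le e^{-s}g(z).
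$$

We have $p\le1$ everywhere. On $[20,\infty)$, Theorem III.1 and $g(z)\le Ce^{-z/2}$ give $p\le Cg$ and $p^{1+\delta_0}\le CF$. Hence (13) implies

$$
q(z)\le C\big(2^{-J}+Jz^{-6}\big)g(z).
$$

Taking $J=\lceil6\log_2z\rceil$ proves the claim for $z\ge20$. For $1\le z\le20$, use $q\le p\le Cg$. ∎

### Proof of Proposition IV.2

For $\beta>0$, define the nonnegative martingale

$$
\mathcal W_s^\beta:=\int_0^1\exp\big\{\sqrt2\beta Y_s(t)-\beta^2(s+1)\big\}\,dt .
$$

We first show that $\mathcal W_\infty^{1-\varepsilon}/(2\varepsilon)\to\mathcal D$ in probability as $\varepsilon\downarrow0$. Analogous statements for other models are in [20], [2].

Fix $A\ge1$ and use the notation of Lemma C.3. For $0\le\varepsilon\le\frac14$, put $\psi_\varepsilon(x):=\sinh(\varepsilon x)/\varepsilon$, with $\psi_0(x):=x$. Since $\psi_\varepsilon''=\varepsilon^2\psi_\varepsilon$ and $\psi_\varepsilon(0)=0$, the following are nonnegative martingales:

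$$
N_s^\varepsilon(t):=e^{(1-\varepsilon^2)(s+1)}\,\psi_\varepsilon\big(U_s(t)+A\big)\,e^{-U_s(t)}\,\mathbf 1_{S_{s,t}},\qquad \bar N_s^\varepsilon:=\int_0^1N_s^\varepsilon(t)\,dt .
$$

For $r\ge1$, Lemma C.3(i) gives

$$
\mathrm EN_r^\varepsilon(t)^2\le C_A\,e^rr^{-3/2}\int_0^\infty x\,\psi_{1/4}(x)^2e^{-x}\,dx\le C_A\,e^rr^{-3/2}.
$$

Points at distance $e^{-r}$ have conditionally independent increments after time $r$. Hence, uniformly in $\varepsilon$ and for $s\ge1$,

$$
\mathrm E\big(\bar N_\infty^\varepsilon-\bar N_s^\varepsilon\big)^2\le2\int_s^\infty e^{-r}\,\mathrm EN_r^\varepsilon(0)^2\,dr\le C_As^{-1/2}.
$$

For fixed $s$ we have $\bar N_s^\varepsilon\to\bar N_s^0$ as $\varepsilon\downarrow0$. It follows that $\bar N^\varepsilon_\infty\to\bar N_\infty^0$ in probability.

On $\Omega_A$,

$$
\bar N_s^0=\mathcal D_s+A\mathcal W_s^1,\qquad 2\varepsilon\bar N_s^\varepsilon=e^{\varepsilon A}\mathcal W_s^{1-\varepsilon}-e^{-\varepsilon A}\mathcal W_s^{1+\varepsilon},\qquad \mathcal W_s^{1+\varepsilon}\le e^{\varepsilon A}\mathcal W_s^1 .
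$$

Also $\mathrm E[\mathcal W_s^1;\Omega_A]\le\tilde{\mathrm P}_{s,0}(S_{s,0})\to0$, so $\mathcal W_\infty^1=0$ on $\Omega_A$. Letting $s\to\infty$ shows that, on $\Omega_A$,

$$
\mathcal D=\bar N_\infty^0,\qquad \frac{\mathcal W^{1-\varepsilon}_\infty}{2\varepsilon}=e^{-\varepsilon A}\bar N^\varepsilon_\infty .
$$

Since $\mathrm P(\Omega_A)\to1$, both convergence claims follow.

For $\beta<1$, the variable $\mathcal W_\infty^\beta$ is the total mass of subcritical chaos on $[0,1]$, with covariance $2\log(1/|t-t'|)$ and exponent $\beta$. Its law does not depend on the approximation used [28]. Theorem 1.1 of [27], with both endpoint weights equal to zero, states that for $0<\theta<1$,

$$
\mathrm E(\mathcal W_\infty^\beta)^\theta=\frac{(2\pi)^\theta\beta^{-\theta\beta^2}}{\Gamma(1-\beta^2)^\theta}\cdot\frac{\Gamma_\beta\big(\frac1\beta+(1-\theta)\beta\big)^2\,\Gamma_\beta\big(\frac2\beta+(2-\theta)\beta\big)\,\Gamma_\beta\big(\frac1\beta-\theta\beta\big)}{\Gamma_\beta\big(\frac1\beta\big)\,\Gamma_\beta\big(\frac1\beta+\beta\big)^2\,\Gamma_\beta\big(\frac2\beta+(2-2\theta)\beta\big)} .
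$$

Here $\Gamma_\beta(x)$ is the double gamma function. It is positive and jointly continuous for $\beta,x>0$, and $\Gamma_1(x)=(2\pi)^{(x-1)/2}/G(x)$.

For $\beta=1-\varepsilon$ we have $\Gamma(1-\beta^2)\sim1/(2\varepsilon)$. So the $\theta$-th moment of $\mathcal W_\infty^{1-\varepsilon}/(2\varepsilon)$ converges to the right side of (8). Applying this with a larger exponent below one gives uniform integrability, which proves (8). Letting $\theta\downarrow0$ in (8) shows that $\mathrm P(\mathcal D>0)=1$. ∎

### Proof of Theorem IV.2

Fix $z$. We first let $\alpha\to0$ along the given sequence with $s$ fixed and large, and then let $s\to\infty$.

*Step 1: the tail of $Q_rw$.* Put $\omega(x):=e^xw(x)\le C(1+x_+)$. A Gaussian change of measure gives

$$
Q_rw(x)=e^{-r-x}\,\mathrm E\,\omega(x+\sqrt{2r}\,\xi).
$$

In particular,

$$
Q_rw(x)\le Ce^{-r-x}\big(1+|x|+\sqrt r\big). \tag{14}
$$

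Suppose that $1\le r\le x$. The derivative of the expectation in $r$ is $(2r)^{-1}\mathrm E[(\xi^2-1)\,\omega(x+\sqrt{2r}\,\xi)]=O(x/r)$. By (10), $e^u\bar w(u)=Ku_++O(1)$ on $\mathbb R$. So the average of the expectation over times in $[r,r+\log2]$ is $Kx+O(\sqrt r)$. Therefore

$$
Q_rw(x)=e^{-r}xe^{-x}\Big(K+O\Big(\frac1r+\frac{\sqrt r}x\Big)\Big),\qquad1\le r\le x. \tag{15}
$$

*Step 2: one cell.* Divide $[0,1]$ into $\lceil s^{1/20}e^s\rceil$ cells of equal length $d$. Define $r$ by $d=e^{-s-1-r}$, so that $r\sim\frac1{20}\log s$. Fix $\lambda\in(0,1]$ and put $r':=r-\log\lambda+e^{-1-r}$.

Let $I$ be an interval of length $\lambda d$, and suppose that $x_\alpha\to x-2(s+1)$. We claim that

$$
Q_{r'}w(x)\le\liminf_{\alpha\to0}\mathrm P\Big(\sup_IR_s>y(x_\alpha)\Big)\le\limsup_{\alpha\to0}\mathrm P\Big(\sup_IR_s>y(x_\alpha)\Big)\le Q_rw(x). \tag{16}
$$

By (2), for $|t|\le d$ the covariance of $R_s$ lies between

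$$
(1-\alpha)e^{-\alpha s}-|t|^\alpha\quad\text{and}\quad(1-\alpha)e^{-\alpha s}-|\vartheta t|^\alpha,
$$

where $\vartheta^\alpha:=1-\alpha e^{-(1+r)(1-\alpha)}$. Note that $\log\vartheta\to-e^{-1-r}$. Slepian's inequality thus places $\sup_IR_s$ stochastically between the two variables

$$
\sqrt{(1-\alpha)e^{-\alpha s}-\ell^\alpha}\;\xi+\ell^{1/n}M,\qquad \ell=\vartheta\lambda d\ \text{ and }\ \ell=d .
$$

If $\ell\to e^{-s-1-\rho}$ with $\rho>0$, then $n$ times the quantity under the square root tends to $2\rho$. Also $\sqrt n\,y_0(\ell^{-1/n}-1)\to2(s+1+\rho)$. The probability that the displayed variable exceeds $y(x_\alpha)$ therefore tends to $Q_\rho w(x)$. This proves (16).

*Step 3: summing over cells.* Let $u_i^-$ and $u_i^+$ be the minimum and maximum of $U_s$ on cell $i$. Call the cell *regular* if

$$
u_i^-\ge s^{1/5}\quad\text{and}\quad u_i^+-u_i^-\le s^{-1/80}.
$$

We claim that, as $s\to\infty$,

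$$
\mathcal E_s:=e^{s+1}d\sum_{i\text{ irregular}}\big(|u_i^-|+s^{1/5}\big)e^{-u_i^-}\to0\quad\text{in probability}. \tag{17}
$$

Let $t_i$ be the left endpoint of cell $i$. In the notation of Lemma C.3,

$$
\mathrm E[\mathcal E_s;\Omega_A]\le\max_i\,\tilde{\mathrm E}_{s,t_i}\Big[\big(|u_i^-|+s^{1/5}\big)e^{u_i^+-u_i^-};\ i\text{ irregular},\ S_{s,t_i}\Big].
$$

By Lemma C.3(ii), the event $\{u_i^+-u_i^->s^{-1/80}\}$ has tilted probability at most $Ce^{-cs^{1/40}}$. Its contribution vanishes by Cauchy–Schwarz, since the integrand has second moment $O(s)$. Outside this event, irregularity forces $-A<U_s(t_i)\le s^{1/5}+1$. By Lemma C.3(i), this contributes at most $C_As^{3/5-3/2}$. This proves (17).

Recall that $e^{-r}=e^{s+1}d$. By (14), the irregular cells contribute at most $C_z\mathcal E_s$ to $\sum_iQ_rw(z+u_i^-)$. Their contribution to $\mathcal D_s$ is at most $\mathcal E_s$ in absolute value. On regular cells, (15) applies with uniformly vanishing error. Hence, in probability,

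$$
\sum_iQ_rw(z+u_i^-)\to Ke^{-z}\mathcal D,\qquad \sum_{i\text{ regular}}Q_{r'}w(z+u_i^+)\to\lambda Ke^{-z}\mathcal D. \tag{18}
$$

The largest term of the first sum also tends to zero in probability.

*Step 4: upper bound on $w$.* Condition on $(Y_u)_{u\le s}$, which is independent of $R_s$. Integration by parts shows that $\sqrt n\,X_s\to\sqrt2\,Y_s$ uniformly on $[0,1]$ as $\alpha\to0$.

On each cell, replace $X_s$ by its maximum. The covariance of $R_s$ is nonnegative. So by Slepian's inequality, the probability of no exceedance is at least the product of the corresponding probabilities over the cells. By (16) and Fatou's lemma,

$$
1-w(z)\ge\mathrm E\prod_i\big(1-Q_rw(z+u_i^-)\big).
$$

By (18), the right side converges to $\mathrm E\exp\{-Ke^{-z}\mathcal D\}$.

*Step 5: lower bound on $w$.* Keep the same conditioning and fix $\lambda<1$. For each regular cell $i$, let $I_i$ be its left portion of length $\lambda d$. Define

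$$
E_i:=\Big\{\sup_{I_i}R_s>y(z)-\min_{\text{cell }i}X_s\Big\},\qquad \pi_i:=\mathrm P(E_i).
$$

Each $E_i$ implies $M>y(z)$. By (14) and (16), $\pi_i\le e^{-s^{1/5}/2}$ once $s$ is large and then $\alpha$ is small.

Call two cells neighbors if their distance is less than $e^{-s}$. Each cell has at most $Cs^{1/20}$ neighbors, and $E_i$ is independent of the family of events of its non-neighbors. The Chen–Stein bound [1, Theorem 1] states that, with $\Pi:=\sum_i\pi_i$,

$$
\big|\mathrm P(\text{no }E_i\text{ occurs})-e^{-\Pi}\big|\le\frac1\Pi\sum_{i,j\text{ neighbors}}\Big(\pi_i\pi_j+\mathbf 1\{i\ne j\}\,\mathrm P(E_i\cap E_j)\Big).
$$

If there is no regular cell, the left side is zero.

After rescaling by $e^s$, distinct intervals $I_i$ are at distance at least $c_\lambda s^{-1/20}$. Lemma C.2 therefore bounds each summand by

$$
2(\pi_i+\pi_j)\exp\{-c_\lambda s^{1/5-3/20}\}.
$$

The Chen–Stein error is thus at most $Cs^{1/20}e^{-c_\lambda s^{1/20}}$. Using (16) and then (18), we obtain

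$$
1-w(z)\le\mathrm E\exp\{-\lambda Ke^{-z}\mathcal D\}.
$$

Letting $\lambda\uparrow1$ finishes the proof. ∎

## Appendix B. Proofs in Section V

### Proof of Theorem V.1

(i) By Theorems IV.2 and IV.3, $\sqrt n\,(M-y_0)$ converges in law to $\Lambda+\log\mathcal D+1-2\gamma-\log2\pi$. Lemma C.1 gives $\sqrt n\,y_0=2n+a_1n^{1/3}-\frac12+o(1)$, and the claim follows.

(ii) Take $\alpha=2H$, so that $n=1/H$. On $[0,1]$, the process $(X-X(0))/\sqrt2$ has the law of $B_{2H}$. By Lemma C.1, it suffices to show that $\mathrm EM=y_0+O(n^{-1/2})$. The upper bound follows by integrating Theorem III.1.

For the lower bound we use the argument of Dekking and Host [10]. Let $M_1$ and $M_2$ be the suprema of $X$ over $[0,\frac14]$ and $[\frac34,1]$. By (3),

$$
\mathrm E|M_1-M_2|=2\big(\mathrm E\max(M_1,M_2)-\mathrm EM_1\big)\le2(1-4^{-1/n})\,\mathrm EM\le Cn^{-1/2}.
$$

Replacing $X$ by $R_{\log2}$ changes each supremum by $O(n^{-1/2})$ in $L^1$, and makes the two independent and identically distributed. Jensen's inequality then gives $\mathrm E|M_1-\mathrm EM_1|\le Cn^{-1/2}$. By (3), the same bound holds for $M$.

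Since $\mathrm P(M>y_0-Cn^{-1/2})\ge c$ by Theorem III.1, we conclude that $\mathrm EM\ge y_0-Cn^{-1/2}$. ∎

## Appendix C. Supporting lemmas

**Lemma C.1.** *As $n\to\infty$,*

$$
y_0=2\sqrt\mu+a_1\mu^{-1/6}+O(\mu^{-5/6}),\qquad D_{n-1}'(y_0)\sim\sqrt{2\pi}\,\mu^{\mu/2+1/12}e^{-\mu/2}\,\mathrm{Ai}'(a_1).
$$

*Moreover, $b(0)\to2$ and $g(z)\to ze^{-z}$ locally uniformly. For large $n$, the following hold:*

1. *$b(0)<2$, and $g(z)\le Ce^{-z/2}$ for $z>0$.*
2. *$v(z)/z$ is nonincreasing and at most one on $(0,\infty)$.*
3. *$v(z)\ge z/2$ on $[0,cn^{1/3}]$.*
4. *$2v'(z)/v(z)\ge-b(z)$ for $z>0$.*

*Proof.* Olver's turning point asymptotics [24] give the expansion of $y_0$. They also give, locally uniformly in $x$,

$$
D_{\mu-1/2}\big(2\sqrt\mu+x\mu^{-1/6}\big)=\sqrt{2\pi}\,\mu^{\mu/2-1/12}e^{-\mu/2}\big(\mathrm{Ai}(x)+o(1)\big).
$$

By the differential equation, the normalized second derivatives in $x$ converge too, and hence so do the first. This gives the formula for $D'_{n-1}(y_0)$. The claims about $b(0)$ follow from the expansion of $y_0$.

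Next, $v''=Vv$, where $V(z):=(y(z)^2/4-\mu)/n$. The function $V$ increases on $[0,\infty)$, satisfies $-Cn^{-2/3}\le V(0)<0$, and tends to zero locally uniformly. Hence $v(z)\to z$ and $g(z)\to ze^{-z}$.

On $(0,\infty)$, the function $v$ is concave up to the zero of $V$. Beyond that point it is positive and convex and tends to zero, so it decreases. This proves (2). It follows that $g(z)\le ze^{-b(0)z/2}$, which gives (1). It also follows that $v''\ge-Cn^{-2/3}z$, which gives (3).

For (4), let $m(z):=e^{(y(z)^2-y_0^2)/2}$ and $u:=gm$. On $(0,\infty)$,

$$
(u'/m)'=-(1-1/n)\,u/m<0 .
$$

If $u'\le0$ at some point, then $u\to-\infty$, contradicting $u>0$. Hence $g'/g>-b$, and $v'/v=g'/g+b/2>-b/2$. ∎

**Lemma C.2.** *Let $R$ be either $X$ or $R_0$. Let $E$ and $E'$ be events determined by $R$ on two sets at distance at least $\delta\in(0,1]$. Then*

$$
\mathrm P(E\cap E')\le\max\{\mathrm P(E),\mathrm P(E')\}^{1+c\delta^3}.
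$$

*Proof.* Write $R=R'+R''$, where $R':=R_{\log(1/\delta)}$ and $R''$ is independent of $R'$. The Fourier transform of $k(\cdot/L)$ is

$$
\kappa_L(\theta):=\frac{2(1-\cos L\theta)}{L\theta^2}.
$$

The spectral density of $R'$ is

$$
\alpha(1-\alpha)\int_0^\delta\kappa_L(\theta)L^{\alpha-1}\,dL\ge c\,\alpha\,\delta^2\min(1,\theta^{-2}),
$$

as one sees by restricting the integral to $[\delta/2,\delta]$. The spectral density of $R''$ is at most

$$
\alpha\kappa_1(\theta)+\alpha\int_\delta^1\kappa_L(\theta)\,\frac{dL}L\le C\alpha\,\delta^{-1}\min(1,\theta^{-2}).
$$

Thus $R'$ carries at least a fraction $c\delta^3$ of the variance of every linear functional of $R$.

The process $R'$ is independent on the two sets. So linear functionals of $R$ on the two sets have correlation at most $\rho:=1-c\delta^3$ in absolute value. For Gaussian families with this property, Nelson's hypercontractive inequality [22], [18] states that

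$$
\mathrm P(E\cap E')\le\big(\mathrm P(E)\,\mathrm P(E')\big)^{1/(1+\rho)} .
$$

The claim follows. ∎

**Lemma C.3.** *Let $\tilde{\mathrm P}_{s,t}$ be the probability measure with density $e^{s+1-U_s(t)}$. For $A\ge1$, put*

$$
S_{s,t}:=\Big\{\min_{r\le s}U_r(t)>-A\Big\},\qquad \Omega_A:=\bigcap_{s\ge0,\ t\in[0,1]}S_{s,t}.
$$

*(i) For $s\ge1$ and $x>0$, we have $\tilde{\mathrm P}_{s,t}\big(S_{s,t},\ U_s(t)+A\in dx\big)\le CAx\,s^{-3/2}\,dx$. Also $\tilde{\mathrm P}_{s,t}(S_{s,t})\to0$ as $s\to\infty$.*

*(ii) Under $\tilde{\mathrm P}_{s,t}$, the process $U_s(t+xe^{-s})-U_s(t)$, $0\le x\le1$, is a Brownian motion with drift $2$ and variance $4$ per unit time.*

*(iii) $\mathrm P(\Omega_A)\to1$ as $A\to\infty$.*

*Proof.* Under $\tilde{\mathrm P}_{s,t}$, the process $(U_r(t))_{r\le s}$ is a driftless Brownian motion with variance $2$ per unit time, started from $N(0,2)$. The reflection principle gives (i).

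Part (ii) follows from $\mathrm E\,Y_s(t)Y_s(t')=s+1-e^s|t-t'|$, valid for $|t-t'|\le e^{-s}$.

For (iii), note that $U$ is almost surely bounded on $[0,1]^2$. So consider the event that $\min_{[0,1]}U_s$ first reaches $-A$ during $(j,j+1]$, for an integer $j\ge1$. Cover $[0,1]$ by $\lceil e^j\rceil$ subintervals of length at most $e^{-j}$. For such an interval $I$, with left endpoint $t$, put

$$
\Delta:=\sup_{j\le s\le j+1,\ t'\in I}|U_s(t')-U_j(t)| .
$$

The increments after time $j$ are unaffected by the tilt $\tilde{\mathrm P}_{j,t}$, and after rescaling their law does not depend on $j$. Together with (ii), this gives $\tilde{\mathrm P}_{j,t}(\Delta\ge x)\le Ce^{-cx^2}$.

If the first hit occurs in $I$, then $S_{j,t}$ holds and $U_j(t)+A\le\Delta$. Change measure, and split according to $\Delta\in[m-1,m)$. By (i), this event has probability at most

$$
Ce^{-j-A}\sum_{m\ge1}e^m\min\big\{e^{-c(m-1)^2},\ Am^2j^{-3/2}\big\}\le Ce^{-j-A}\big(Aj^{-3/2}\big)^{3/4}.
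$$

Summing over the intervals and over $j\ge1$ gives at most $CA^{3/4}e^{-A}$, which proves (iii). ∎
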